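\documentclass[10pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}

\begin{document}
\title{The negative density singularity of the virial series
of hard spheres in $D\ge 20$ dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in every dimension $D\ge 20$ the equation of state of hard
spheres has a singularity with exponent $D/2-1$ at a negative packing fraction
between $-1.14\cdot2^{-D}$ and $-2^{-D}$. It follows that the virial series
diverges inside the fluid phase, and that the virial coefficients $B_k$ change
sign at a set of orders $k$ of positive upper density.
\end{abstract}

\section{Introduction}

For hard spheres of diameter $\sigma$ in $D$ dimensions the pressure is given
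at small density by the virial series
\begin{equation}
\frac{P}{k_BT}=\rho+\sum_{k=2}^\infty B_k\rho^k,\qquad
V\equiv2B_2=\frac{\pi^{D/2}\sigma^D}{\Gamma(1+D/2)} .
\label{virial}
\end{equation}
We write $R$ for its radius of convergence and $z$ for the activity. The
packing fraction is $\eta=2^{-D}V\rho$.

Ree and Hoover \cite{RH} found in 1964 that $B_4$ becomes negative as $D$
increases. Clisby and McCoy \cite{CM} computed $B_k$ for $k\le10$ and
$D\le8$. They found alternating signs for $D\ge5$, and proposed that the series
is eventually governed by a singularity off the positive real axis. They also
stressed that finitely many coefficients cannot decide this. The computations
were later carried to $k=12$ for $D=3$ by Wheatley \cite{W} (see also
\cite{SK}), and to $k=64$ for $12<D\le100$ by Zhang and Pettitt \cite{ZP}.

A singularity on the negative axis is present in two approximations. One is the
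sum of the ring diagrams, from which Frisch and Percus \cite{FP} predicted the
radius $\eta=2^{-D}$ for $D\to\infty$ (see also \cite{CM2}). The other is the
Percus--Yevick theory in odd dimensions \cite{RRLS}. For the full series the
rigorous results are lower bounds on $R$. These begin with Lebowitz and Penrose
\cite{LP}, and include Groeneveld's bound $VR>0.23$ and its refinements
\cite{RT}. We know of no earlier proof, in any dimension $D\ge2$, which
determines the exponent of a singularity of (\ref{virial}). Our main result is
the following.

\begin{theorem}\label{main}
Let $D\ge20$ and $\varepsilon=0.062\,(3/4)^{(D-20)/2}$. There is a density
$\rho_*$ with
\begin{equation}
1\le V\rho_*\le(1-\varepsilon)^{-2}<1.14
\end{equation}
such that (\ref{virial}) continues analytically along $(-\rho_*,0]$. As
$\rho\downarrow-\rho_*$ the derivatives of $P$ of order $N<D/2-1$ have finite
limits, and for every integer $N>D/2-1$
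\begin{equation}
(-1)^{N-1}\frac{d^NP}{d\rho^N}=(\rho+\rho_*)^{D/2-1-N+o(1)} .
\label{exponent}
\end{equation}
\end{theorem}

The exponent is the one suggested by the ring diagrams. The theorem shows that
it survives, at fixed $D$, when all diagrams are included.

Section \ref{large} gives the consequences for $B_k$, and Sections
\ref{memory}--\ref{sing} prove Theorem \ref{main}. We set $\sigma=1$ and
measure all volumes in units of $V$, so that the unit ball has volume one.
Positive constants $c,C$ may depend on $D$, on $N$ and on fixed small
exponents. We shall often use the sharp Young inequality \cite{BBL}, in the
form familiar from entropy power inequalities \cite{BC}. For $p\ge2$
non-negative functions on $\mathbb R^D$ it gives
\begin{equation}
\|f_1*\cdots*f_p\|_\infty\le\Gamma_p^{D/2}
\prod_{i=1}^p\|f_i\|_1^{1-1/p}\|f_i\|_\infty^{1/p},\qquad
\Gamma_p=\frac{p^{p-2}}{(p-1)^{p-1}}\le\frac ep .
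\label{young}
\end{equation}

\section{Signs and size of $B_k$ for large $k$}
\label{large}

\begin{theorem}\label{signs}
Let $D\ge20$.

(a) We have $R\le\rho_*$, and $k^{D/2+\xi}\rho_*^k|B_k|$ is unbounded for every
$\xi>0$.

(b) The physical pressure is analytic for $0\le V\rho\le1.15$, so $\rho=R$ is
not a singular point of (\ref{virial}). The orders $k$ at which $B_k$ changes
sign have positive upper density. So do the sets $\{k:B_k<0\}$ and
$\{k:B_k>0\}$.
\end{theorem}

\begin{proof}
(a) The point $-\rho_*$ is singular, so $R\le\rho_*$. If the sequence were
bounded, then for large $N$ the left side of (\ref{exponent}) would be
$O((\rho+\rho_*)^{D/2+\xi-1-N})$, which is false.

(b) We use three known results.
\begin{itemize}
\item For a repulsive potential of finite range the pressure is analytic in $z$
below the spectral threshold of G\"obel et al.\ \cite{G}. This range contains
every $z\ge0$ with $\inf_q(1-z\hat f(q))>0$, where $\hat f$ is the Fourier
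transform of the Mayer function.
\item $d\log\rho/d\log z\ge1/(1+Vz)$ (Ginibre \cite{Gi}).
\item If the sign changes of the coefficients of a real power series have
density zero, then the positive point of its circle of convergence is singular
(Fabry; see \cite[Theorem A]{E}).
\end{itemize}
The projection to $\mathbb R^3$ of the uniform distribution on a ball is
radially decreasing, so it is a mixture of uniform distributions on balls.
Hence $-\hat f/V$ is an average of values of $3(\sin x-x\cos x)/x^3$. This
function is positive for $0<x\le4.4$, and is at least
$-3\sqrt{1+x^2}/x^3>-0.16$ for $x\ge4.4$. Thus $P$ is an analytic function of
$\rho$ as long as $0\le Vz\le6$.

We bound the density at $Vz=6$ by the method of Jenssen, Joos and Perkins
\cite{JJP}. In a translation invariant Gibbs state let $T$ be the part of the
unit ball which is not excluded by centers outside that ball, and let
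$y=6\langle|T|\rangle$. The probability that the ball contains no center is
$\rho/z$. Given $T$ it is at least $e^{-6|T|}$, so $V\rho\ge6e^{-y}$. The mean
number of centers in the ball is $V\rho$. Given $T$ it is at least
$6\int_Te^{-6|T\cap B(x,1)|}dx$. By (\ref{young}),
\[
\int_T|T\cap B(x,1)|\,dx\le(3/4)^{10}|T| ,
\]
so Jensen's inequality gives $V\rho\ge0.71y$. If $V\rho\le1.15$ then
$y\le1.62$, and so $V\rho>1.18$. Hence $V\rho>1.15>VR$, and Fabry's theorem
completes the proof.
\end{proof}

\section{Finite Memory Approximants}
\label{memory}

We write the density as a sum over self-repelling paths and switch on the
repulsion one loop length at a time. Approximation by finite memory, and the
continuity argument of Lemma \ref{boot}, are borrowed from the theory of
self-avoiding walks \cite{K,MS}. Related path weights and estimates occur in
\cite{H,DP}.

\subsection{Paths}

For small $|z|$ the density of hard spheres with centers confined to $\Lambda$
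satisfies
\begin{equation}
\rho_\Lambda(x)=z\,1_\Lambda(x)\exp\Big(-V\int_{|y-x|<1}
\rho_{\Lambda\setminus B(x,|y-x|)}(y)\,dy\Big).
\label{MP}
\end{equation}
This is the identity of Michelen and Perkins \cite{MP}, a continuum form of
Weitz's recursion.

A \emph{path} $\gamma$ is a sequence of $|\gamma|\ge0$ steps, each a vector in
the unit ball. We write $x(\gamma)$ for the sum of the steps, $\gamma_{\le j}$
for the first $j$ steps, and $\alpha\gamma$ for concatenation. A step from
$x_i$ to $x_{i+1}$ leaves a \emph{hole}, the open ball
$B(x_i,|x_{i+1}-x_i|)$. For $l\ge2$ let $I_l(\gamma)=1$ if $|\gamma|\ge l$ and
the endpoint of $\gamma$ lies in the hole centered $l$ steps earlier, and let
$I_l(\gamma)=0$ otherwise. We call $l$ the \emph{lag}. Given numbers
$s_l\in[0,1]$, put $A=\prod_l(1-s_lI_l)$ and consider
\begin{equation}
w(\gamma)=\zeta\int_{|y|<1}A(\gamma y)\,e^{w(\gamma y)}dy,\qquad
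t=\zeta e^{w(\emptyset)},\qquad\lambda=\log t .
\label{rec}
\end{equation}
Iteration from $w=0$ gives the minimal solution, a power series in $\zeta$ with
non-negative coefficients. It satisfies $w(\alpha\gamma)\le w(\gamma)$ term by
term. The radius of convergence $\zeta_s$ of $w(\emptyset)$ is at least $1/e$.

By (\ref{MP}), if all $s_l=1$ then $t=-V\rho$ at $\zeta=-Vz$. The coefficient
of $\zeta^k$ in $w(\emptyset)$ involves only the $s_l$ with $l\le k$.

From now on $s$ has finite \emph{memory} $n$, meaning that $s_l=0$ for $l>n$.
Then $w$ lies in the space $\cB$ of bounded functions of the last $n$ steps,
whose supremum norm we denote by $\|\cdot\|$. Parameters with
$0<\zeta<\zeta_s$ are called \emph{subcritical}. All estimates below are
uniform in $s$ and in subcritical $\zeta$.

Define the step weight $\theta=\zeta Ae^w\le t$, and
\[
\cL f(\gamma)=\int\theta(\gamma y)f(\gamma y)\,dy,\qquad
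W(\beta|\alpha)=\prod_{j=1}^{|\beta|}\theta(\alpha\beta_{\le j}),\qquad
W(\beta)=W(\beta|\emptyset).
\]
The basic inequality is
\begin{equation}
W(\alpha\beta)=W(\alpha)W(\beta|\alpha)\le W(\alpha)W(\beta).
\label{sub}
\end{equation}
Let $W_j$ be the measure $W(\beta)d\beta$ on paths of $j$ steps. Let
$c_j=\|\cL^j\|$ be its mass, and put $K=\sup_jc_j\ge c_0=1$. Let $F_j$ be the
density of $x(\beta)$ under $W_j$, and put $M_j=\|F_j\|_\infty$. Then
$M_1\le t$ and $M_{i+j}\le KM_j$.

The bounded function $h=1+\zeta\partial_\zeta w$ satisfies $h=1+\cL h$.
Therefore $h=\sum_{j\ge0}\cL^j1$, and
\[
\chi\equiv h(\emptyset)=\sum_jc_j=\frac{d\lambda}{d\log\zeta}<\infty .
\]
We denote by $\mu=\chi^{-1}\sum_jW_j$ the associated probability measure on
paths.

We next bound the effect of a past $\alpha$. Put
$J_\alpha(\gamma)=\sum_{l>|\gamma|}s_lI_l(\alpha\gamma)$ and
$d_\alpha(\gamma)=w(\gamma)-w(\alpha\gamma)$. Both vanish for $|\gamma|\ge n$.
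We have $\theta(\alpha\gamma)\ge\theta(\gamma)(1-J_\alpha-d_\alpha)$, so
$d_\alpha\le\cL(J_\alpha+d_\alpha)$. By iteration,
\[
J_\alpha(\gamma)+d_\alpha(\gamma)\le
R_\alpha(\gamma)\equiv\sum_{r\ge0}\int W_r(d\gamma')\,J_\alpha(\gamma\gamma').
\]
We call $\gamma'$ the \emph{side path}. It follows that
\begin{equation}
W(\beta|\gamma)\ge W(\beta|\alpha\gamma)\ge
W(\beta|\gamma)\Big(1-\sum_{j=1}^{|\beta|}R_\alpha(\gamma\beta_{\le j})\Big).
\label{inter}
\end{equation}
Write $W(\beta|\alpha)=W(\beta)(1-U(\alpha,\beta))$ with $0\le U\le1$. For
$i,j\ge1$ and $r\ge0$ define the triangle diagrams
\[
q_{ijr}=\int W_i(d\alpha)W_j(d\beta)W_r(d\gamma')\,
I_{i+j+r}(\alpha\beta\gamma'),\qquad q=\sum_{i,j,r}q_{ijr}.
\]
Then (\ref{sub}) and (\ref{inter}) give, for all $i$ and $j$,
\begin{equation}
\iint W_iW_j\,U\le K^2q,\qquad \sum_j\iint W_iW_j\,U\le K\chi q .
\label{Ubound}
\end{equation}

\subsection{Bounds on the diagrams}

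\begin{lemma}\label{boot}
We have $q\le\varepsilon$, $K\le(1-\varepsilon)^{-1}<1.07$,
$t\le(1-\varepsilon)^{-2}<1.14$ and $M_j\le Cj^{-5}$. For every $m$ the
integral operator $U$ on $L^2(W_m)$ has norm less than $0.27$.
\end{lemma}

\begin{proof}
Both $K$ and $t$ are continuous in $\zeta$, and $K=1$, $t=0$ at $\zeta=0$. So
it suffices to derive the bounds assuming $K\le1.07$ and $t\le1.14$. We
estimate $q$ for $D=20$. For larger $D$ the bound on each term gains at least a
factor $(3/4)^{(D-20)/2}$.

There are $\binom l2$ triples with $i+j+r=l$. The set $\{I_l=1\}$ of paths with
$l$ steps consists of closed rings of $l+1$ steps in which the closing step is
shorter than the first. By symmetry and (\ref{young}) its volume is at most
$\frac12\Gamma_{l+1}^{10}$. Lag $l$ therefore contributes at most
$\frac12\binom l2(1.14)^l\Gamma_{l+1}^{10}$ to $q$. For $l=2,\dots,10$ these
numbers are below
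\[
.0366,\ .0119,\ .0040,\ .0015,\ .0007,\ .0003,\ .0002,\ .0001,\ .0001,
\]
with sum $0.0554$. In general they are at most $5507(1.14)^l(l+1)^{-8}$. This
convex function is below $5.5\cdot10^{-5}$ on $[11,20]$ and below
$7.1\cdot10^{-6}$ on $[21,150]$. So these lags contribute less than $0.0015$.

For longer lags we use (\ref{sub}) and (\ref{young}) in the form
\[
M_{pj}\le K^{p-1}(e/p)^{10}M_j .
\]
The factor is below $6.3\cdot10^{-12}$ for $p=50$ and below $10^{-5}$ for
$p=10$. Hence $M_j\le6.3\cdot10^{-12-5k}Kt$ for $j\ge50\cdot10^k$, and in
particular $M_j\le Cj^{-5}$. If $150\cdot10^k<l\le1500\cdot10^k$, one of
$i,j,r$ is at least $50\cdot10^k$. All lags above $150$ thus contribute at most
\[
6.3\cdot10^{-12}K^3t\,\frac{1500^3}{6}\sum_{k\ge0}10^{-2k}<0.0051 .
\]
This proves $q\le\varepsilon$.

Since $c_j\to0$, we have $K=c_j$ for some $j$. Then (\ref{Ubound}) gives
$K\ge c_{2j}\ge K^2(1-\varepsilon)$. Next,
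\[
K\ge c_1=t\int e^{-d_y(\emptyset)}dy\ge t\Big(1-\int R_y(\emptyset)\,dy\Big).
\]
The last integral is $\sum_jq_{1j0}$ with $W_1(d\alpha)$ replaced by $dy$, and
the estimates above bound it by $\varepsilon$. So $t\le(1-\varepsilon)^{-2}$.
Finally, the Hilbert--Schmidt norm of $U$ is at most
$K\sqrt\varepsilon<0.27$.
\end{proof}

\begin{lemma}\label{diffusive}
For $j\ge2$ we have $M_j\le Cj^{-D/2}(\log j)^C$ and
$S_j\equiv\int W_j|x|^2\le Cj(\log j)^C$. In particular $M_j\le Cj^{-9}$.
\end{lemma}

\begin{proof}
Let $j$ be large and $m=\lceil\sqrt j\,\rceil$. For blocks
$\beta_1,\dots,\beta_p$ of $m$ steps each,
\[
W(\beta_1\cdots\beta_p)\le\overline W\equiv
\prod_iW(\beta_i)\prod_i\big(1-U(\beta_i,\beta_{i+1})\big).
\]
Let $\bar c_p$ be the mass of $\overline W$. We pass from $\overline W$ to $W$
by replacing $W(\beta_{i+1}|\beta_i)$ with
$W(\beta_{i+1}|\beta_1\cdots\beta_i)$ for $i=2,3,\dots$ in turn. By
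(\ref{inter}) each replacement involves only triangles of lag greater than $m$,
and their sum is at most $C\sum_{l>m}l^2l^{-5}$. So
$\bar c_p\le K+Cpm^{-2}\max_{p'<p}\bar c_{p'}$. By induction $\bar c_p\le2$ for
$p\le m$.

Let $p=2r+1$ be the largest odd integer with $pm\le j$, and fix the odd
numbered blocks. Under $\overline W$ the $r$ even numbered blocks are then
independent. Each has a weight bounded by $W_m$, of mass $z_i\le K$ say. There
are two cases.
\begin{itemize}
\item At least $r/2$ of the $z_i$ are $\ge1/4$. By (\ref{young}) the density of
the total displacement is at most $4(2e/r)^{D/2}M_m\prod z_i$. The integral of
$\prod z_i$ over the odd blocks is $\bar c_p$.
\item Otherwise the density is at most $M_mK^r4^{1-r/2}$. The odd blocks have
mass at most $K^{r+1}$, so this case contributes at most $4K(K^2/2)^rM_m$.
\end{itemize}
Therefore $j^{D/2}M_j\le Cm^{D/2}M_m$. Iterating $O(\log\log j)$ times gives
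the first bound.

For $i<k$ consider $\int\overline W\,x(\beta_i)\cdot x(\beta_k)$, and expand
the factors $1-U$ between blocks $i$ and $k$. A term which contains a factor
$1$ vanishes, as is seen by reflecting all blocks to its right. In the
remaining term, the blocks before $i$ and those after $k$ integrate to
functions bounded by $2$. So this term is at most $4(0.27)^{k-i}S_m$ in
modulus. Hence $S_j\le C(pS_m+m^2)$, that is, $1+S_j/j\le C(1+S_m/m)$, and we
iterate again.
\end{proof}

\subsection{The critical point}

A real bounded solution of (\ref{rec}) with $\zeta>0$ for which $\cL$ has
spectral radius below one is the minimal solution, because the difference
$d\ge0$ of the two satisfies $d\le\cL d$. This condition is open, and
$\|(1-\cL)^{-1}\|=\chi$. By the implicit function theorem a subcritical
solution therefore extends analytically in $(s,\zeta)$, or in $(s,\lambda)$,
and remains subcritical for as long as $\chi$ stays bounded.

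Since $\zeta\le t<1.14$, the radius $\zeta_s$ is finite, and $\chi\to\infty$ as
$\zeta\uparrow\zeta_s$. Let $\lambda_s$ be the limiting value of $\lambda$.

\begin{lemma}\label{crit}
We have $1\le e^{\lambda_s}\le(1-\varepsilon)^{-2}$, and
\[
\tfrac1{10}\min(1,\lambda_s-\lambda)\le\chi^{-1}\le\lambda_s-\lambda,\qquad
1-Kj/\chi\le c_j\le2K\,2^{-j/(2\chi)} .
\]
\end{lemma}

\begin{proof}
The $c_j$ are submultiplicative. Some $i\le2\chi$ has $c_i\le1/2$, which gives
the upper bound on $c_j$. If $c_j<1$ then $\chi\le Kj/(1-c_j)$, which gives the
lower bound. With $t\ge c_1$ this shows $e^{\lambda_s}\ge1$.

Differentiating $h=1+\cL h$ gives
$\zeta\partial_\zeta\chi=\chi\mu(h^2)-\chi^2$. Now $h\le\chi$, and $c_j\le K$
implies $\mu(h)=\chi^{-1}\sum(j+1)c_j\ge\chi/(2K)$. Thus
$-d\chi^{-1}/d\lambda=\chi^{-3}\zeta\partial_\zeta\chi$ is at most $1$, and is
at least $1/10$ when $\chi\ge10$. Integrate from $\lambda$ to $\lambda_s$.
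\end{proof}

\section{Analytic Continuation in the Density}
\label{cont}

We now regard $\ell=\log\zeta$ as a function of $s$ and $\lambda$. With memory
$n$ it continues a distance $c/n$ past the critical point.

Fix a subcritical $(s,\lambda)$ and let $n_0=\min(n,\chi)$. For $f\in\cB$ the
problem
\begin{equation}
\phi=\cL\phi+f-\bar f,\qquad\phi(\emptyset)=0,\qquad\bar f\ \text{constant},
\label{poisson}
\end{equation}
has the unique solution $\bar f=\mu(f)$, $\phi=\Phi f\equiv
(1-\cL)^{-1}(f-\mu(f))$. We claim that
\begin{equation}
\|\Phi\|\le Cn_0 .
\label{Phi}
\end{equation}
The bound $2\chi$ is clear. For the other bound write
$\phi=\cL^n\phi+O(n\|f\|)$ and subtract the value at $\emptyset$. This gives
\[
\phi(\alpha)=-\int W_n(d\beta)U(\alpha,\beta)\phi(\beta)+O(n\|f\|).
\]
By Lemma \ref{boot} we get $\phi=O(n\|f\|)$ in $L^2(W_n)$, and the same
equation then gives this uniformly.

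Change $\lambda$ to $\lambda+b$. Let $\delta$ and $v$ be the resulting changes
of $\ell$ and of $\ell+w$. Equation (\ref{rec}) becomes
$v=\delta+\cL(e^v-1)$ with $v(\emptyset)=b$. With $\hat h=h/\chi\in[0,1]$ this
is equivalent to
\begin{equation}
v=b\hat h+\Phi f,\qquad \delta=b/\chi-\mu(f),\qquad f=\cL(e^v-1-v).
\label{fix}
\end{equation}
By (\ref{Phi}) this is a contraction on $\|v\|\le2|b|$ for complex
$|b|\le c/n_0$. So $v$ and $\delta$ are analytic in that disc.

Put $\cL_bf=\cL(e^vf)$. For small $c$ we have $\|(\cL_b-\cL)\Phi\|\le1/2$. So
(\ref{poisson}) with $\cL_b$ in place of $\cL$ has a unique solution. Its
constant $\bar f=\mu_b(f)$ is analytic in $b$, with $\|\mu_b\|\le2$ and
$\mu_b(1)=1$. Taking $\phi=f-f(\emptyset)\partial_bv$ shows that
$\mu_b(f-\cL_bf)=\delta'(b)f(\emptyset)$. Hence for every $k$
\begin{equation}
\mu_b(f)=\mu_b(\cL_b^kf)+\delta'(b)\sum_{j<k}\cL_b^jf(\emptyset).
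\label{inv}
\end{equation}

Differentiating (\ref{rec}) with respect to $s_l$ at fixed $\lambda$ gives a
problem of the form (\ref{poisson}). Therefore, for $l\le n$,
\begin{equation}
E_l\equiv\frac{\partial\ell}{\partial s_l}=\mu(e_l)\ge\mu(I_l)\ge0,\qquad
e_l(\gamma)=-\zeta\int\frac{\partial A}{\partial s_l}(\gamma y)\,
e^{w(\gamma y)}dy .
\label{E}
\end{equation}
The inequality uses $-\partial A/\partial s_l\ge AI_l$.

Let $e_{l,b}$ be $e_l$ with the extra factor $e^{v(\gamma y)}$ in the
integrand. It vanishes on paths of fewer than $l-1$ steps. So by (\ref{inv})
the continuation of $E_l$ is
\[
E_l(\lambda+b)=\mu_b(g_b),\qquad
g_b(\alpha)=\cL_b^{l-1}e_{l,b}(\alpha)
=\int Q(\alpha,\beta)\exp\Big(\sum_{j=1}^lv(\alpha\beta_{\le j})\Big)d\beta .
\]
Here $|\beta|=l$, the weight $Q$ does not depend on $b$, and
$0\le Q(\alpha,\beta)\le tW(\beta_{\le l-1})1_{|x(\beta)|<1}$. Consequently
\begin{equation}
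|E_l(\lambda+b)|\le C\min(M_{l-1},c_{l-1})\qquad\text{for }|b|\le c/n .
\label{Ebound}
\end{equation}

\begin{lemma}\label{stable}
If $s$ and $s'$ have memory $n^2$, and $s_l=s'_l=1$ for $l\le n$, then
$|\lambda_s-\lambda_{s'}|\le Cn^{-6}$.
\end{lemma}

\begin{proof}
By (\ref{Ebound}) and Cauchy's estimate,
$\partial\chi^{-1}/\partial s_l=\partial_\lambda E_l=O(n^2l^{-9})$. Move along
the segment from $s$ to $s'$ at fixed $\lambda$. While the solution is
subcritical, $\chi^{-1}$ changes by at most $C_1n^{-6}$. Start from
$\lambda=\lambda_s-20C_1n^{-6}$ with $n$ large. By Lemma \ref{crit}, $\chi$
then stays bounded, so $\lambda<\lambda_{s'}$. Now exchange $s$ and $s'$.
\end{proof}

For real $u>1$ define the \emph{model $u$} by $s_l=\min(1,(u-l+1)_+)$. It has
memory $n=\lceil u\rceil$. Denote its $\ell$ and $\lambda_s$ by $\ell_u$ and
$\lambda_u$, and its $E_n$ by $\mathcal E_u$. Then
$\partial_u\ell_u=\mathcal E_u$ for non-integer $u$. By Lemma \ref{stable}
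there is a number $\lambda_*$ with
\begin{equation}
|\lambda_u-\lambda_*|\le Cu^{-6}.
\label{lambdastar}
\end{equation}
We define $\rho_*=e^{\lambda_*}/V$. Lemma \ref{crit} gives the bounds on
$\rho_*$ stated in Theorem \ref{main}.

For fixed $\lambda<\lambda_*$, $\chi$ is bounded as $u\to\infty$. So the
$\ell_u$ are analytic and uniformly bounded in a fixed disc about $\lambda$,
and they increase with $u$ on the real axis. By Vitali's theorem they converge,
with all derivatives, to an analytic function $\ell_\infty$ on
$(-\infty,\lambda_*)$. The series (\ref{rec}) converge to the Mayer series
uniformly near $\zeta=0$. Hence $\ell_\infty$ is the continuation of
$\log(-Vz(\rho))$. Since $dP=k_BT\rho\,d\log z$, the virial series continues
analytically along $(-\rho_*,0]$, and there
\begin{equation}
\frac1{k_BT}\frac{dP}{d\rho}=\ell_\infty'(\lambda),\qquad\lambda=\log(-V\rho).
\label{Pell}
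\end{equation}

\section{Singularity Analysis}
\label{sing}

Upper bounds on diagrams cannot show that a singularity exists, because
different diagrams might cancel. We exclude this in two steps. First, to
leading order the long loops all contribute with the same sign to every
derivative of $\ell$. Second, their total weight is not too small.

\subsection{The sign of the long loops}

\begin{lemma}\label{positive}
Let $n=\lceil u\rceil$ be large and $\omega=1/(10D)$. Suppose that $\lambda$ is
subcritical for the model $u$, with $\chi\ge n^{0.9}$. Then there is an
$a\in[0,1]$ such that for each fixed $N$
\[
\mathcal E_u^{(N)}(\lambda)=(an)^N\mathcal E_u(\lambda)+O(n^{N-D/2-\omega}).
\]
If $\chi\ge3n$ then $a\ge1/2$.
\end{lemma}

\begin{proof}
By Cauchy's estimate it suffices to prove that
\begin{equation}
\mu_b(g_b)=e^{anb}\mu(g_0)+O(n^{-D/2-\omega})\qquad\text{for }|b|\le c/n,
\label{goal}
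\end{equation}
where $g_b$ is taken with $l=n$. Let $m=\lceil\sqrt n\,\rceil$. Let $[\gamma]$
denote the last $m$ steps of $\gamma$, or $\gamma$ itself if it is shorter.

\emph{Step 1: $v$ is nearly linear in $b$.} Fix a path $\alpha$ and put
$\Delta(\gamma)=v(\gamma)-v(\alpha\gamma)$. From $v=\delta+\cL(e^v-1)$ we get
\[
|\Delta|\le(1+C/n)\,\cL|\Delta|+(C/n)\,d_\alpha ,
\]
and $\Delta(\gamma)=0$ for $|\gamma|\ge n$. At most $n$ holes and $n$ lengths
of side path enter $R_\alpha$. So for $i\ge m$ we have
$\int W_i\,d_\alpha\le n^2KM_i\le Cn^{-5/2}$. Iteration gives, uniformly in
$\alpha$,
\begin{equation}
\int W_m|\Delta|\le Cn^{-5/2},\qquad
\int W_m(d\gamma)\,|\hat h(\gamma)-\hat h(\alpha\gamma)|\le Cn^{-3/2}.
\label{local}
\end{equation}
The second bound follows from the first by Cauchy's formula in $b$.

Let $\tilde v=v-b\hat h$. By (\ref{fix}), $\tilde v(\emptyset)=0$ and
$\tilde v=\cL\tilde v+O(n^{-2})$. Iterate this $m$ times, use (\ref{local}),
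and subtract the value at $\emptyset$. The result is
\[
\tilde v(\alpha)=-\int W_m(d\beta)U(\alpha,\beta)\tilde v(\beta)+O(n^{-3/2}).
\]
As in the proof of (\ref{Phi}), it follows that
$\|v-b\hat h\|\le Cn^{-3/2}$.

\emph{Step 2: a law of large numbers.} Put
\[
Y(\beta)=\sum_{j=m}^{|\beta|}\hat h([\beta_{\le j}]),\qquad
X_j^2=\min_y\int W_j\,(Y-y)^2 .
\]
Since $Y(\beta\beta')=Y(\beta)+Y(\beta')+O(m)$, inequality (\ref{sub}) gives
\[
X_{i+j}\le\big(K(X_i^2+X_j^2)\big)^{1/2}+Cm .
\]
Each doubling of the length thus costs a factor $\sqrt{2K}<2^{0.55}$. So
$X_j\le Cm(n/m)^{0.55}\le Cn^{0.8}$ for $j\le n$.

Let $r=\lceil n^{1-2\omega}\rceil$ and $n'=n-r$. Define $a\in[0,1]$ by
$an=c_{n'}^{-1}\int W_{n'}Y$. With (\ref{local}) we obtain, uniformly in
$\alpha$,
\[
\int W_{n'}(d\beta)\,\Big|\sum_{j\le n'}\hat h(\alpha\beta_{\le j})-an\Big|
\le Cn^{0.8}.
\]
In the exponent of $g_b$, the last $r$ steps and the error from Step 1
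contribute $O(n^{-2\omega})$. Given the first $n'$ steps, the weight for the
last $r$ steps to close the loop is at most $tM_{r-1}$. Therefore, by Lemma
\ref{diffusive},
\begin{equation}
\|g_b-e^{anb}g_0\|\le Cn^{-2\omega}M_{n-1}+Cn^{-0.2}M_{r-1}
\le Cn^{-D/2-\omega}.
\label{gb}
\end{equation}

By (\ref{Ubound}), $\int W_m(1-\hat h)\le K\varepsilon$. If $\chi\ge3n$ then
$c_{n'}\ge0.64$. Each term of $Y$ then has mean at least
$1-K^3\varepsilon/0.64>0.8$, and so $a\ge1/2$.

\emph{Step 3: $\mu_b(g_0)$ is nearly independent of $b$.} By (\ref{fix}),
$|\delta'(b)|\le Cn^{-0.9}$. Taking $k=n$ in (\ref{inv}) gives, for
$f\in\cB$,
\begin{equation}
|\mu_b(f)|\le Cn^{0.1}\max_{j\le n}\int W_j|f| .
\label{dom}
\end{equation}
Write a path of more than $m$ steps as $\alpha=\alpha'[\alpha]$. Fix $\beta$
with $|\beta|\le n$. Integrating first over the last $i>m$ steps of $\alpha$,
for each of the older holes, gives
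\[
\int W_j(d\alpha)\sum_{k\le|\beta|}R_{\alpha'}([\alpha]\beta_{\le k})
\le Cn^2\sum_{i>m}M_i\le Cn^{-2}.
\]
Put $g(\alpha)=g_0([\alpha])$, and let $\phi$ be any bounded function of
$[\alpha]$. By (\ref{inter}), which holds in the same way for $Q$, and by
(\ref{dom}),
\begin{equation}
\mu_b(g_0-g)=O(n^{-1}M_{n-1}),\qquad
\mu_b\big(\cL^m\phi-(\cL^m\phi)([\,\cdot\,])\big)=O(n^{-1}\|\phi\|).
\label{forget}
\end{equation}

On $L^2(W_m)$ the operator $(1+U)^{-1}$ differs from $1$ by less than $1/2$ in
norm. So we can choose a constant $\bar g$ and a function $\phi$, both
$O(\|g\|)$ and independent of $b$, with
\[
\phi+U\phi=g-\bar g,\qquad\int W_m\phi=0 .
\]
Define $\phi$ on shorter paths by the first equation, and on longer ones by
$\phi(\alpha)=\phi([\alpha])$. Then
$g-\bar g=\phi-(\cL^m\phi)([\,\cdot\,])$. Now $\|\cL_b^m-\cL^m\|\le Cm/n$, and
(\ref{inv}) gives $\mu_b(\phi-\cL_b^m\phi)=O(mn^{-0.9}\|\phi\|)$. With
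(\ref{forget}) and $\|g\|\le tM_{n-1}$ we conclude that
\[
\mu_b(g_0)=\bar g+O(n^{-0.4}M_{n-1}).
\]
Together with (\ref{gb}) this proves (\ref{goal}).
\end{proof}

\subsection{The weight of the long loops}

\begin{lemma}\label{lower}
Fix $0<\xi<1/10$. Let $L$ be a large integer and $n=\lceil L^{1-\xi}\rceil$.
Suppose that $\lambda$ is subcritical, with $\chi\ge20L$, for every $s$ of
memory $6L$ which has $s_l=1$ for $l\le n$. Then
\[
\ell_{6L}(\lambda)-\ell_n(\lambda)\ge L^{1-D/2-\xi-o(1)} .
\]
\end{lemma}

\begin{proof}
Put $s_l=\kappa$ for $n<l\le6L$. By (\ref{E}), $\ell$ increases with
$\kappa\in[0,1]$, and it suffices to show that
\begin{equation}
\sum_{n<l\le6L}\mu(I_l)\ge L^{1-D/2-o(1)}\qquad
\text{for }0\le\kappa\le L^{-\xi}.
\label{loops}
\end{equation}
Let $\pi_j=(1-|j-2L|/L)_+$, let $\psi$ be the indicator of $B(0,1/4)$, and put
\[
H_i=\sum_j\pi_{j+i}\,F_j*\psi .
\]
These functions are even. By Lemma \ref{crit}, $c_j\ge1/2$ for $j\le3L$. By
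Lemma \ref{diffusive}, $H_0$ therefore has mass at least $cL$ in a ball of
radius $L^{1/2+o(1)}$. The Cauchy--Schwarz inequality gives
\begin{equation}
\|H_0\|_2^2\ge L^{2-D/2-o(1)} .
\label{H}
\end{equation}
Since $\|F_j\|_2^2\le KM_j$, we have for $i\le n$
\[
\|H_i-H_0\|_2\le nL^{-D/4+o(1)}=o(\|H_0\|_2).
\]

Let $y$ denote the first step of $\beta$, and consider
\[
\Sigma=\sum_{j,k}\pi_j\pi_k\int\mu(d\alpha)\int_{|\beta|=j,\,|\beta'|=k}
W(\beta\beta'|\alpha)\,(\psi*\psi)(x(\beta\beta'))\,1_{|y|>1/2}\;
d\beta\,d\beta' .
\]
The integrand vanishes unless $I_{j+k}(\alpha\beta\beta')=1$, and
$\psi*\psi\le1$. So $\Sigma$ is at most $2L$ times the left side of
(\ref{loops}). By (\ref{inter}), $W(\beta\beta'|\alpha)1_{|y|>1/2}$ is at least
\[
W(\beta)W(\beta')\Big(1-1_{|y|\le1/2}-\sum_iR_\alpha(\beta_{\le i})
-\sum_iR_{\alpha\beta}(\beta'_{\le i})\Big).
\]
The term $1$ contributes exactly $\|H_0\|_2^2$ to $\Sigma$.

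Consider next the parts of the two sums with lag at most $n$. Each involves at
most $n$ steps on either side of a junction. Cut these steps off by
(\ref{sub}). Whatever their displacement, the rest of $\beta$ and $\beta'$ sums
to at most $\|H_i\|_2\|H_{i'}\|_2$ with $i,i'\le n$. The steps which were cut
off form a triangle diagram with the side path. The term $1_{|y|\le1/2}$ is
treated in the same way. Together these terms are at most
\[
(2\varepsilon+2^{-D}t+o(1))\|H_0\|_2^2\le\tfrac12\|H_0\|_2^2 .
\]

The parts with lag greater than $n$ carry a factor $\kappa$. Fix $j$ and $k$.
In each such term the loop $\beta\beta'$ is divided into two arcs, and a third
strand joins the ends of the arcs. If the hole belongs to $\alpha$, this strand
consists of the side path and the part of $\alpha$ after the center of the
hole. If the hole belongs to $\beta$, it is the side path alone. By
(\ref{sub}) each strand is bounded by at most two independent paths. Up to
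sign, the displacements of the three strands agree to within $2$.

Integrate first over the two longest strands. The longest has more than $L$
steps. If the second longest has $p$ steps, then by Lemma \ref{diffusive} the
term is at most $L^{-D/2+o(1)}(1+p)^{-9}$. A term is specified by the position
of the hole, the point where the side path starts, and the length of the side
path. There are $O(L^3)$ terms in all. For $p<L$ the third strand and one arc
have at most $p$ steps, and this leaves $O((1+p)^3)$ choices. The sum over $p$
therefore converges. After summing over $j$ and $k$, the long lags contribute
at most $\kappa L^{2-D/2+o(1)}$, which is $o(\|H_0\|_2^2)$ by (\ref{H}).

Hence $\Sigma\ge L^{2-D/2-o(1)}$, and (\ref{loops}) follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $\tau=\lambda_*-\lambda$, $N\ge1$ and $\nu=N+1-D/2$. Choose $u_0$ so large
that for $u\ge u_0$ the bound (\ref{lambdastar}) is less than a quarter of the
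radius in (\ref{Ebound}). Then $\ell_{u_0}$ and each $\mathcal E_u$ continue
analytically along the real axis past $\lambda_*$, and
\begin{equation}
|\mathcal E_u^{(N)}(\lambda)|\le Cu^{\nu-1}(\log u)^C\qquad
\text{for }\lambda\le\lambda_* .
\label{crude}
\end{equation}
The identity $\ell_{u_1}=\ell_{u_0}+\int_{u_0}^{u_1}\mathcal E_u\,du$ holds for
$\lambda<0$, where every model is subcritical. By continuation it holds for
$\lambda<\lambda_*$. Letting $u_1\to\infty$ gives
\begin{equation}
\ell_\infty^{(N)}(\lambda)=\ell_{u_0}^{(N)}(\lambda)
+\int_{u_0}^\infty\mathcal E_u^{(N)}(\lambda)\,du .
\label{sum}
\end{equation}
If $\nu<0$, dominated convergence shows that (\ref{sum}) has a finite limit as
$\tau\to0$.

Let $\nu\ge0$, and fix a small $\xi>0$. For $u\ge\tau^{-1/2}$ and small $\tau$,
(\ref{lambdastar}) and Lemma \ref{crit} show that $\lambda$ is subcritical with
\[
1/(2\tau)\le\chi\le20/\tau .
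\]
By (\ref{Ebound}) and the exponential decay of $c_j$, the range
$u>\tau^{-1-\xi}$ contributes $O(1)$ to (\ref{sum}). Since $\xi$ is arbitrary,
(\ref{crude}) gives $|\ell_\infty^{(N)}|\le\tau^{-\nu-o(1)}$.

Now let $\nu>0$, so that $\nu\ge1/2>\omega$. The range $u<\tau^{-1/2}$
contributes at most $\tau^{-\nu/2-o(1)}$ in modulus. For
$\tau^{-1/2}\le u\le\tau^{-1-\xi}$ Lemma \ref{positive} applies. Its error
terms integrate to $O(\tau^{-(1+\xi)(\nu-\omega)})$, and its main terms are
non-negative.

Take $L=\lfloor1/(40\tau)\rfloor$ and $n=\lceil L^{1-\xi}\rceil$, and keep only
the main terms with $n\le u\le6L$. For these $a\ge1/2$. The hypothesis of Lemma
\ref{lower} holds by Lemmas \ref{crit} and \ref{stable} and
(\ref{lambdastar}). So the terms kept contribute at least
\[
(n/2)^N\big(\ell_{6L}(\lambda)-\ell_n(\lambda)\big)
\ge\tau^{-\nu+(N+1)\xi+o(1)} .
\]
For small enough $\xi$ this dominates all the errors. Letting $\xi\to0$ we find
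\[
\ell_\infty^{(N)}(\lambda)=\tau^{-\nu+o(1)} .
\]

By (\ref{Pell}), $d^NP/d\rho^N$ equals $k_BT\rho^{1-N}$ times the sum of
$\ell_\infty^{(N)}$ and a fixed linear combination of lower derivatives. The
lower derivatives are of smaller order. Finally, $\rho$ is negative and
$\tau\sim(\rho+\rho_*)/\rho_*$. This gives the finite limits for $N<D/2-1$, and
(\ref{exponent}) for $N>D/2-1$. \qed

\section{Conclusion}

For every $D\ge20$ the hard sphere equation of state is singular at a negative
packing fraction of modulus $2^{-D}(1+O((3/4)^{D/2}))$, with exponent $D/2-1$.
The virial series diverges at densities where the fluid is still analytic, and
its coefficients change sign infinitely often. In these dimensions this
confirms the proposal of Clisby and McCoy \cite{CM} that the leading
singularity lies off the positive real axis.

By Lemma \ref{crit}, $dz/d\rho$ is positive on $(-\rho_*,0]$ and tends to zero
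at $-\rho_*$. So $-\rho_*$ is the density at the repulsive-core singularity
\cite{LF} which limits the Mayer series.

We have not proved that $R=\rho_*$, or that the signs alternate at every order.
Both would require control of $P$ at complex densities. If $B_k$ does have the
asymptotic form $Ak^{-\alpha}(-\rho_*)^{-k}$, then Theorem \ref{main} forces
$\alpha=D/2$ and $A<0$. The value $20$ is set by the numerical estimate in
Lemma \ref{boot}, and the dimensions $2\le D\le19$ are not covered.

\end{document}
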